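\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{Def}{Definition}[section]
\newtheorem{theorem}[Def]{Theorem}
\newtheorem{lemma}[Def]{Lemma}
\newtheorem{prop}[Def]{Proposition}
\newtheorem{cor}[Def]{Corollary}
\newcommand{\scl}{\operatorname{scl}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PSL}{\mathrm{PSL}(2,\mathbb{Z})}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\la}{\mathsf{a}}
\newcommand{\lb}{\mathsf{b}}
\newcommand{\lc}{\mathsf{c}}
\newcommand{\st}{\mathsf{q}}

\title{On irrational stable commutator lengths\\ in mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that stable commutator length is not rational on the mapping class group of a closed oriented surface of genus at least 2. In fact, every real number computable in polynomial time, such as $\sqrt2$ or $\pi$, is congruent modulo $\Z$ to the stable commutator length of a pseudo-Anosov element. We also show that no algorithm decides whether two mapping classes have the same stable commutator length. The same results hold for hyperelliptic mapping class groups, for braid groups on at least five strands and for the right-angled Artin group $(F_2\times F_2)*\Z$.
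\end{abstract}

\section{Introduction}
Let $G$ be a group. For $x\in[G,G]$, write ${\rm cl}_G(x)$ for the smallest number of commutators needed to express $x$. The \textit{stable commutator length} of $x$ is $\scl_G(x)=\lim_{k\to\infty}{\rm cl}_G(x^k)/k$. A general reference is \cite{Cal}.

Let $\Sigma_{g,n}$ be a connected oriented surface of genus $g$ with $n$ punctures and no boundary, let $\M_{g,n}$ be its mapping class group, and put $\M_g=\M_{g,0}$.

The study of scl on $\M_g$ began with Dehn twists. Endo and Kotschick \cite{EK} and Korkmaz \cite{Kor} proved that their stable commutator lengths are positive. Monden \cite{Mon} improved the upper bounds by evaluating quasimorphisms on relations, and showed that separating and nonseparating twists in $\M_2$ have different stable commutator lengths. Calegari and Fujiwara \cite{CF} gave lower bounds for pseudo-Anosov elements, and Bestvina, Bromberg and Fujiwara \cite{BBF16} characterized the mapping classes with positive scl. Exact nonzero values are scarce. They include the value $1/2$ for a boundary twist \cite{BKM} and the values of some elements of hyperelliptic mapping class groups \cite{CMS}. To our knowledge, all values found so far in these groups are rational.

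It is natural to ask which numbers occur, and whether there is a general method for finding them. Calegari \cite{CalFree} proved that scl is rational and computable in free groups. Rationality also holds in virtually free groups, such as $\M_1$, and in many graphs of groups \cite{Chen}. On the other hand, Zhuang \cite{Zhu} found transcendental values in central extensions of Stein--Thompson groups, and Heuer \cite{Heu} realized all nonnegative right-computable numbers in recursively presented groups.

We show that rationality fails from genus 2 on. A real number $\xi$ is \textit{computable in polynomial time} if a Turing machine, given $k\geq0$, finds an integer $p_k$ with $|\xi-p_k2^{-k}|\leq 2^{-k}$ in time polynomial in $k$. Examples are $\pi$, $e$ and all real algebraic numbers.

\begin{theorem}\label{thm1}
Suppose that $3g-3+n\geq3$. For every real number $\xi$ computable in polynomial time, there is a pseudo-Anosov element $x\in[\M_{g,n},\M_{g,n}]$ such that
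\[
\scl_{\M_{g,n}}(x)\equiv\xi\pmod{\Z}.
\]
\end{theorem}

Thus scl takes both transcendental and irrational algebraic values on $\M_g$ for every $g\geq2$ (compare \cite[Question 5.48]{Cal}). In a free group of rank at least 2, the residues modulo $\Z$ are exactly the rational ones \cite{CalFree,CalSails}. Our second result shows that a comparison such as the one in \cite{Mon} cannot be made by any general procedure.

\begin{theorem}\label{thm2}
Suppose that $3g-3+n\geq3$. Neither of the following can be decided by an algorithm, for elements $x,y\in[\M_{g,n},\M_{g,n}]$ given as words in a finite generating set:
\begin{description}
\item[{\rm (1)}] whether $\scl_{\M_{g,n}}(x)$ is rational,
\item[{\rm (2)}] whether $\scl_{\M_{g,n}}(x)=\scl_{\M_{g,n}}(y)$.
\end{description}
\end{theorem}

Both theorems are cases of a more general statement. Call an essential subsurface \textit{small} if it is a one-holed torus or a four-holed sphere, where a hole may be a puncture. The curve graph of a small subsurface is the Farey graph, and the mapping classes supported in the subsurface act on it through $\PSL$.

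\begin{theorem}\label{thm3}
Let $G$ be a finitely generated group and $p:G\to\M_{g,n}$ a homomorphism with the following properties.
\begin{description}
\item[{\rm (a)}] $p(G)$ contains two independent pseudo-Anosov elements.
\item[{\rm (b)}] There are disjoint small subsurfaces $Y_1,Y_2$ and subgroups $G_1,G_2$ of $G$ with $[G_1,G_2]=1$, such that $p(G_i)$ is supported in $Y_i$ and acts on its Farey graph as a finite index subgroup of $\PSL$.
\end{description}
Then for every $\xi$ computable in polynomial time there is $x\in[G,G]$ such that $p(x)$ is pseudo-Anosov and $\scl_G(x)\equiv\xi\pmod\Z$. Moreover, both problems in Theorem~\ref{thm2} are undecidable for $G$.
\end{theorem}

\begin{cor}\label{cor}
In each of the following groups, every real number computable in polynomial time is a value of {\rm scl} modulo $\Z$, and both problems in Theorem~\ref{thm2} are undecidable:
\begin{description}
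\item[{\rm (1)}] the hyperelliptic mapping class group $\mathcal H_g$ for $g\geq2$,
\item[{\rm (2)}] the braid group $B_n$ for $n\geq5$,
\item[{\rm (3)}] the right-angled Artin group $(F_2\times F_2)*\Z$.
\end{description}
\end{cor}

Since $\M_{g,n}$ is virtually free when $3g-3+n\leq1$, the only groups $\M_{g,n}$ for which we leave rationality undecided are $\M_{0,5}$ and $\M_{1,2}$. Our elements are long words, and we do not determine the stable commutator length of a Dehn twist.

The proof runs as follows. We place a product $F\times F$ of free groups on $Y_1\cup Y_2$, and encode a Turing machine in a finite graph whose edges are labelled by $F\times F$. We join the labels into one element $w$, using long connecting elements. Surfaces bounded by powers of $w$ then correspond to decompositions of the graph into weighted closed walks. In the best decomposition the machine runs forever, and its $k$th round has weight proportional to $2^{-k}$. This gives an upper bound on $\scl(w)$ which involves a binary expansion of $\xi$. The matching lower bound comes from the rigidity of the connecting elements and from a quasimorphism which records the future output of the machine.

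Several ideas are borrowed. Turing machines were written as rewriting systems by Post \cite{Post}, and relations were encoded in $F\times F$ by Mihailova \cite{Mih}. Our counting functions are variants of those of Brooks \cite{Bro} and Rolli \cite{Rol}. We extend them by summing over projections, as in \cite{HO,FPS}, with the help of the projection systems of \cite{BBF15,BBFS}. Cutting a surface into pieces belonging to the factors of a free product is the method of \cite{CalSails,Chen}.

\section{Preliminaries}
\subsection{Stable commutator lengths and quasimorphisms}
\begin{Def}
A function $\varphi:G\to\mathbb R$ is a quasimorphism if its defect
\[
D(\varphi)=\sup_{x,y\in G}|\varphi(xy)-\varphi(x)-\varphi(y)|
\]
is finite. It is homogeneous if its restriction to every cyclic subgroup is a homomorphism.
\end{Def}

We use the following facts from \cite[Chapter 2]{Cal}. The homogenization $x\mapsto\lim\varphi(x^k)/k$ of a quasimorphism $\varphi$ is homogeneous and has defect at most $2D(\varphi)$. A homogeneous quasimorphism is invariant under conjugation and additive on commuting elements, and it descends to the quotient by a finite normal subgroup. Homomorphisms do not increase scl.

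\begin{theorem}[Bavard \cite{Bav}]\label{bavard}
For $x\in[G,G]$, the number $\scl_G(x)$ is the least $c\geq0$ such that $|\varphi(x)|\leq2cD(\varphi)$ for all homogeneous quasimorphisms $\varphi$ on $G$.
\end{theorem}

In the next lemma, $S$ denotes a compact oriented surface without closed components, equipped with a map to a $K(G,1)$.

\begin{lemma}[{\cite[Sections 2.1 and 2.6]{Cal}}]\label{surf}
{\rm (a)} Let $x\in[G,G]$. Then $\scl_G(x)$ is the infimum of $-\chi^-(S)/2r$ over all $S$ whose boundary components represent positive powers of $x$. Here $r$ is the sum of the exponents, and $\chi^-(S)$ is the Euler characteristic after disc components are discarded.

{\rm (b)} If $S$ has no disc component and its boundary components represent $x_1,\dots,x_b$, then $|\sum_i\varphi(x_i)|\leq-\chi(S)D(\varphi)$ for every homogeneous quasimorphism $\varphi$.
\end{lemma}

\subsection{Projection systems}
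\begin{Def}
A projection system with constant $\theta>0$ consists of a set $\bY$, a metric space $\mathcal C(Y)$ for each $Y\in\bY$, and nonempty subsets $\pi_Y(X)\subset\mathcal C(Y)$ for $X\neq Y$, such that the numbers $d_Y(X,Z)=\diam(\pi_Y(X)\cup\pi_Y(Z))$ satisfy the following.
\begin{description}
\item[{\rm (P0)}] $d_Y(X,X)\leq\theta$.
\item[{\rm (P1)}] If $d_Y(X,Z)>\theta$, then $d_Z(X,Y)\leq\theta$.
\item[{\rm (P2)}] For given $X,Z$, only finitely many $Y$ have $d_Y(X,Z)>\theta$.
\end{description}
The system is strong if $d_Y(X,Z)>\theta$ implies $\pi_Z(X)=\pi_Z(Y)$.
\end{Def}

\begin{theorem}[{\cite[Theorem 4.1 and Lemma 4.13]{BBFS}}]\label{strong}
In a projection system with constant $\theta_0$, one can replace each $\pi_Y(X)$ by a subset of its $\theta_0$-neighborhood so as to obtain a strong system with constant $\theta=11\theta_0$. A group which preserves the old system preserves the new one.
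\end{theorem}

In a strong system, put
\[
[X,Z]=\{Y\neq X,Z \mid d_Y(X,Z)>3\theta\}.
\]
By \cite[Lemma 2.2 and Proposition 2.3]{BBFS}, this finite set is totally ordered by declaring $Y<Y'$ when $d_Y(X,Y')>\theta$, and $[Z,X]$ has the reverse order. In particular,
\begin{equation}\label{order}
Y<Y'\ \Longrightarrow\ \pi_{Y'}(Y)=\pi_{Y'}(X)\ \text{ and }\ \pi_Y(Y')=\pi_Y(Z).
\end{equation}
Given a triangle with vertices $X,Z,V\in\bY$, not necessarily distinct, we say that $Y\in[X,Z]$ is \textit{shared at $X$} if $Y\neq V$ and $\pi_Y(V)=\pi_Y(Z)$. In this case $Y\in[X,V]$ and $d_Y(X,V)=d_Y(X,Z)$, while $Y\notin[Z,V]$. We need the following form of \cite[Lemma 3.6]{BBFS}.

\begin{lemma}\label{tripod}
The elements shared at $X$ form a common initial segment of $[X,Z]$ and $[X,V]$, with the same order in both. No element of $[X,Z]$ is shared at both $X$ and $Z$, and at most two are shared at neither.
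\end{lemma}
\begin{proof}
Let $Y\in[X,Z]$, and suppose that $Y=V$ or $d_Y(X,V)>\theta$. We claim that every $Y'<Y$ is shared at $X$. If $Y=V$, this is \eqref{order}. Otherwise \eqref{order} gives $d_Y(Y',V)>\theta$, so $Y'\neq V$ and $\pi_{Y'}(V)=\pi_{Y'}(Y)=\pi_{Y'}(Z)$.

The claim applies to every $Y$ shared at $X$. As the order is defined in terms of $X$ alone, the first assertion follows. No $Y\in[X,Z]$ is shared at both ends, since $\pi_Y(X)\neq\pi_Y(Z)$. By the triangle inequality, every $Y\in[X,Z]$ satisfies the hypothesis of the claim or the symmetric hypothesis at $Z$. Hence, among any three elements of $[X,Z]$, the first is shared at $X$ or the last is shared at $Z$.
\end{proof}

\begin{lemma}\label{path}
Let $X_0,\dots,X_k\in\bY$ satisfy $X_i\neq X_{i+1}$, $[X_i,X_{i+1}]=\emptyset$ and $d_{X_i}(X_{i-1},X_{i+1})>3\theta$ for all relevant $i$. Then the $X_i$ are distinct,
\[
[X_0,X_k]=\{X_1<\dots<X_{k-1}\}\quad\text{and}\quad d_{X_i}(X_0,X_k)=d_{X_i}(X_{i-1},X_{i+1}).
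\]
\end{lemma}
\begin{proof}
By \cite[Lemma 2.4]{BBFS}, the $X_i$ are distinct and $X_1<\dots<X_{k-1}$ belong to $[X_0,X_k]$. The formula follows from \eqref{order}. Any further element would lie between some $X_i$ and $X_{i+1}$, and would belong to $[X_i,X_{i+1}]$ by \eqref{order}.
\end{proof}

\subsection{Projections in mapping class groups}\label{examples}
From now on, $G$, $p$, $Y_i$ and $G_i$ are as in Theorem~\ref{thm3}, and we write $\Sigma=\Sigma_{g,n}$ and $\M=\M_{g,n}$. We use two kinds of projection systems.

\medskip
\noindent\textit{Small subsurfaces.}
For a small subsurface $Y$, let $\mathcal C(Y)$ be the vertex set of its curve graph. The orientation of $Y$ identifies this graph with the Farey graph, uniquely up to $\PSL$. If small subsurfaces $X\neq Y$ cannot be made disjoint, let $\pi_Y(X)$ be the subsurface projection of $\partial X$ to $Y$, which is nonempty. Whenever the projections involved are defined, (P0)--(P2) hold with a constant $\theta_0$ depending only on $\Sigma$ (see \cite{MM2,Beh,BBF15}).

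There is a finite index normal subgroup $\mathcal S$ of $\M$ such that distinct subsurfaces in one $\mathcal S$-orbit have intersecting boundaries (see \cite{BBF15} and \cite[Sections 2.5 and 2.6]{BBF16}). Thus the small subsurfaces fall into finitely many $\mathcal S$-orbits, each orbit is a projection system, and $\M$ permutes these systems. By Theorem~\ref{strong} we can make them all strong, equivariantly under $\M$.

\medskip
\noindent\textit{Axes.}
The curve graph of $\Sigma$, with metric $d$, is hyperbolic, and its loxodromic isometries in $\M$ are the pseudo-Anosov elements \cite{MM1}. The action of $\M$ is acylindrical \cite{Bow}. Hence each pseudo-Anosov element $f\in p(G)$ lies in a unique maximal virtually cyclic subgroup $E$ of $p(G)$, and $E\cap\gamma E\gamma^{-1}$ is finite for $\gamma\in p(G)\setminus E$ \cite[Section 6]{DGO}. By hypothesis (a) and \cite[Lemma 5.6]{AMS} (see also \cite[Lemma 5.6]{Hull}), we can choose $f$ so that
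\[
E=\langle f\rangle\times K,
\]
where $K$ is a finite normal subgroup of $p(G)$. Fix such an $f$ and put $\bar G=p(G)/K$.

Let $o$ be a component of $\partial Y_1$ which is essential in $\Sigma$. It is fixed by $p(G_1G_2)$. Put $A=Eo$. The translates $\gamma A$, indexed by $p(G)/E$, are called \textit{axes}. With nearest point projections they form a projection system (see \cite[Example 2.1]{BBF15} and \cite[Section 2.7]{BBF16}), which we make strong by Theorem~\ref{strong}. The group $\bar G$ acts on the set of axes, and
\begin{equation}\label{free}
\text{only the identity of $\bar G$ fixes two distinct axes.}
\end{equation}

Let $h,h'\in p(G)\setminus E$ fix $o$, and let $k\in\Z$. Then $o\in A\cap hA$ and $f^ko\in A\cap f^kh'A$. By (P0), the two quantities below are at most $2\theta_0$ for the original projections. For the strong system we therefore have
\begin{equation}\label{axes}
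d_Y(A,hA)\leq\theta\quad(Y\neq A,hA),\qquad |d_A(hA,f^kh'A)-d(o,f^ko)|\leq\theta.
\end{equation}
Also by (P0), the Gromov products of $f^ko$ and $hf^{l}o$ at $o$ are bounded independently of $h,k,l$. The local-to-global principle for broken geodesics then gives a number $k_0$ such that
\begin{equation}\label{pA}
f^{k_1}h_1\cdots f^{k_j}h_j\ \text{ is pseudo-Anosov}
\end{equation}
whenever all $|k_i|\geq k_0$ and all $h_i\in p(G)\setminus E$ fix $o$.

\section{Proofs of the main results}
\subsection{Quasimorphisms with prescribed values}
Put
\[
L=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad R=\begin{pmatrix}1&0\\1&1\end{pmatrix},\qquad \sigma=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad\tau=\sigma L.
\]
Then $\PSL=\langle\sigma\rangle*\langle\tau\rangle$ with $\sigma^2=\tau^3=1$, and we have $L=\sigma\tau$ and $R=\sigma\tau^{-1}$.

\begin{prop}\label{extend}
Let $\psi$ be a homogeneous quasimorphism on $\PSL$ with $\psi(L)=0$. There is a homogeneous quasimorphism $\Phi$ on $\M$ such that $\Phi(x)=\psi(x_Y)$ whenever $x$ is supported in a small subsurface $Y$ and acts on $\mathcal C(Y)$ as $x_Y\in\PSL$. Moreover, $D(\Phi)\leq C\,D(\psi)$, where $C$ depends only on $\Sigma$.
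\end{prop}
\begin{proof}
Write $\delta=D(\psi)$. Implied constants in $O(\delta)$ depend only on $\Sigma$.

Let $u,v\in\PSL$. If the vertices $u\infty$ and $v\infty$ of the Farey graph are at distance $k$, then $u^{-1}v$ is a product of $k+1$ powers of $L$ and $k$ copies of $\sigma$. Hence $|\psi(u^{-1}v)|\leq2k\delta$. For nonempty sets $P,P'$ of vertices, each of diameter at most $\theta$, let $\psi(P,P')$ be the average of the supremum and the infimum of
\[
\{\psi(u^{-1}v)\mid u\infty\in P,\ v\infty\in P'\}.
\]
This set has diameter $O(\delta)$. The function $\psi(P,P')$ is antisymmetric and $\PSL$-invariant, so it is defined on each $\mathcal C(Y)$. It satisfies
\begin{equation}\label{cocycle}
\begin{gathered}
|\psi(P,P')|\leq2\delta\diam(P\cup P'),\\
\psi(P,P')+\psi(P',P'')+\psi(P'',P)=O(\delta).
\end{gathered}
\end{equation}

Let $\bY$ be an $\mathcal S$-orbit of small subsurfaces, with its strong projections. By a \textit{point} of $\bY$ we mean a pair $\hat X=(X,\alpha)$ with $X\in\bY$ and $\alpha\in\mathcal C(X)$. Put $\pi_X(\hat X)=\{\alpha\}$ and $\pi_Y(\hat X)=\pi_Y(X)$ for $Y\neq X$. Define
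\[
\Psi(\hat X,\hat Z)=\sum_{Y\in[X,Z]\cup\{X,Z\}}\psi(\pi_Y(\hat X),\pi_Y(\hat Z)).
\]
Consider the contribution of one $Y\in\bY$ to
\begin{equation}\label{three}
\Psi(\hat X,\hat Z)+\Psi(\hat Z,\hat V)+\Psi(\hat V,\hat X).
\end{equation}
It is $O(\delta)$ by \eqref{cocycle}, because a term omitted from the definition of $\Psi$ has absolute value at most $6\theta\delta$. It is zero if $Y$ is neither a vertex of the triangle $X,Z,V$ nor an element of a side. It is also zero if $Y$ is shared at a vertex, since then $Y$ contributes two opposite terms. By Lemma~\ref{tripod}, at most nine $Y$ remain. Hence \eqref{three} is $O(\delta)$.

Choose a point $\hat X_{\bY}$ of each orbit $\bY$, and put
\[
\Phi_0(x)=\sum_{\bY}\Psi(\hat X_{x\bY},\,x\hat X_{\bY})\qquad(x\in\M).
\]
Applying the estimate for \eqref{three} to the points $\hat X_{xy\bY}$, $x\hat X_{y\bY}$ and $xy\hat X_{\bY}$, and summing over $\bY$, we get $D(\Phi_0)=O(\delta)$. Let $\Phi$ be the homogenization of $\Phi_0$. Other choices of points change $\Phi_0$ by a bounded function, and so do not change $\Phi$.

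Let $x$ be supported in a small subsurface $Y_0$. After taking a power, we may assume that $x\in\mathcal S$. We compute $\lim_k\Psi(\hat X,x^k\hat X)/k$ for each orbit $\bY$, using a convenient point $\hat X$.

If $Y_0\in\bY$, take $\hat X=(Y_0,\alpha)$. The limit is $\psi(x_{Y_0})$. If some $X\in\bY$ is disjoint from $Y_0$, then $x$ fixes $(X,\alpha)$ and the limit is $0$. In the remaining case, $\pi_Y(Y_0)$ is defined for all $Y\in\bY$. For any $X\in\bY$ and $Y\neq X,x^kX$, the original subsurface projections satisfy
\[
d_Y(X,x^kX)\leq d_Y(X,Y_0)+d_{x^{-k}Y}(Y_0,X).
\]
By (P2), the right side is bounded independently of $k$ and $Y$, and the number of $Y$ for which it exceeds $2\theta_0$ is bounded independently of $k$. Passing to the strong projections changes the left side by at most $2\theta_0$. Hence $\Psi(\hat X,x^k\hat X)$ has a bounded number of bounded terms from $[X,x^kX]$. Its two end terms are also bounded. Indeed, $x^k\partial X$ has bounded intersection number with $\partial Y_0$, so its projection to $X$ stays at bounded distance from that of $\partial Y_0$, and the same holds for $x^{-k}\partial X$. The limit is therefore $0$, and $\Phi(x)=\psi(x_{Y_0})$.
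\end{proof}

Let $\Delta$ be a finite alphabet, let $\Delta^*$ be the set of words in $\Delta$ without inverses, and let $\nu:\Delta^*\to[0,12]$ be any function. Let $F$ be the free group on $\Delta$ and two more letters $\#_+,\#_-$, called \textit{separators}. For $B\in\Delta^*$, give the word $\#_+B\#_+$ the weight $\nu(B)$ and the word $\#_-B\#_-$ the weight $-\nu(B)$. Give their inverses the opposite weights. For a cyclically reduced word $u$, let $\varphi_\nu(u)$ be the total weight per period of all occurrences of these words in $\cdots uuu\cdots$. This defines a class function $\varphi_\nu$ on $F$, with $\varphi_\nu(1)=0$. Put $H=F\times F$.

\begin{prop}\label{qm}
There is a homomorphism $H\to G_1G_2$, given by explicit words depending only on $\Delta$, whose composite with $G\to\bar G$ is injective. There is a homogeneous quasimorphism $\Phi$ on $\bar G$ such that
\[
\Phi(u,v)=\varphi_\nu(u)-\varphi_\nu(v)\qquad((u,v)\in H).
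\]
Its defect is at most a constant $D$ which does not depend on $\Delta$ or $\nu$.
\end{prop}
\begin{proof}
Fix $N\geq3$ such that $L^N$ and $R^N$ lie in the images of both $G_1$ and $G_2$, and fix lifts of them to $G_1$ and $G_2$. Let $J$ be twice the rank of $F$, and put
\[
x_j=L^{jN}R^NL^{(2J+j)N}R^NL^{jN}\qquad(1\leq j\leq J).
\]
Define $\iota_1,\iota_2:F\to\PSL$ by sending the generators of $F$ bijectively to the first half and the second half of the $x_j$, respectively.

The \textit{sign sequence} of an element of $\langle\sigma\rangle*\langle\tau\rangle$ is the sequence of exponents $\pm1$ of $\tau$ in its normal form. Consider an alternating product of powers of $L$ and $R$, with exponents of absolute value at least 3. A factor $L^k$ or $R^{-k}$ gives a run of $|k|$ copies of the sign of $k$. Where two factors with exponents of the same sign meet, the runs have different signs and are unchanged. Where two factors with exponents of opposite signs meet, the two adjacent equal signs are replaced by one opposite sign. In neither case do runs merge.

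It follows that, for a reduced word in the $x_j$, the maximal runs longer than $2JN$ are exactly those from the middle factors of its letters. Let the \textit{marker} of $x_j^{\pm1}$ be this run, of length $(2J+j)N$, together with the two neighboring signs. The markers in the sign sequence spell out the word. In particular, $\iota_1$ and $\iota_2$ are injective.

For $i=1,2$ and each weighted word $u=(\#_\pm B\#_\pm)^{\pm1}$, take the part of the sign sequence of $\iota_i(u)$ from the beginning of the first marker to the end of the last. Call it a \textit{pattern}, and give it $(-1)^{i+1}$ times the weight of $u$. For $x\in\PSL$, let $\psi_0(x)$ be the total weight of the occurrences of patterns in its sign sequence. Then $\psi_0(x^{-1})=-\psi_0(x)$.

An occurrence of a pattern stretches between two consecutive occurrences of one of eight markers. So each position of any sign sequence is in at most 24 such occurrences. The sign sequences of $x$, $y$ and $xy$ have the forms $\alpha\beta$, $\beta^{-1}\gamma$ and $\alpha\gamma$, with at most one extra sign at each of the three junctions. In $\psi_0(xy)-\psi_0(x)-\psi_0(y)$, all occurrences away from the junctions cancel. Hence $D(\psi_0)$ is at most an absolute constant. The homogenization $\psi$ of $\psi_0$ satisfies
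\[
\psi(L)=0,\qquad\psi\circ\iota_1=\varphi_\nu,\qquad\psi\circ\iota_2=-\varphi_\nu.
\]

Use the chosen lifts to lift $\iota_i$ to $G_i$. This defines $H\to G_1G_2$. The element $(u,v)$ acts on $\mathcal C(Y_1)$ as $\iota_1(u)$ and on $\mathcal C(Y_2)$ as $\iota_2(v)$, so $H$ embeds in $p(G)$. As $H$ is torsion-free, it also embeds in $\bar G$. Apply Proposition~\ref{extend} to $\psi$, restrict to $p(G)$ and pass to $\bar G$. The formula for $\Phi$ follows because $(u,1)$ and $(1,v)$ commute.
\end{proof}

We regard $H$ as a subgroup of $G$, of $p(G)$ and of $\bar G$. A nontrivial element of $H$ has infinite order and fixes $o$, so it is not in $E$. Thus \eqref{axes} and \eqref{pA} apply to the nontrivial elements of $H$.

\subsection{Connecting elements}
In this subsection we use the strong system of axes. Let $Q$ be a set with nine elements. Choose integers $k(q,j)\geq k_0$, for $q\in Q$ and $1\leq j\leq100$, such that the numbers $d(o,f^{k(q,j)}o)$ exceed $4\theta$ and differ pairwise by more than $2\theta$. This choice does not depend on $\Delta$ or $\nu$. Given a nontrivial element $s\in H$, put
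\[
z_q=f^{k(q,1)}\,s\,f^{k(q,2)}\,s\cdots s\,f^{k(q,100)}\qquad(q\in Q).
\]
After fixing a lift of $f$, we also regard $z_q$ as an element of $G$.

\begin{Def}
A labelled surface is a compact oriented surface $S$ without closed components, together with a map to a $K(\bar G,1)$ and a subdivision of $\partial S$ into labelled arcs. An arc is either an $H$-arc, labelled by an element of $H$, or a $z$-arc, labelled by a symbol $z_q^{\pm1}$. Each arc maps to a based loop representing its label, and the $z$-arcs are pairwise disjoint embedded arcs.

A bridge is a properly embedded arc in $S$ which maps to a null-homotopic loop, and which joins the terminal point of an arc labelled $z_q$ to the initial point of an arc labelled $z_q^{-1}$, for some $q$.
\end{Def}

\begin{lemma}\label{rigid}
Let $S$ be a connected labelled surface with $U>0$ $z$-arcs and no bridge. Suppose that the product of the labels between any two successive $z$-arcs is nontrivial. Then $\chi(S)<0$ and $99U\leq-51\chi(S)$.
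\end{lemma}
\begin{proof}
After a homotopy, subdivide each $z$-arc according to the definition of $z_q$, and call the pieces labelled by powers of $f$ the \textit{$f$-arcs}. Lifting the map to universal covers assigns an element of $\bar G$ to each lifted subdivision point. To a lifted $f$-arc we assign the axis $\gamma A$, where $\gamma$ is the element at either endpoint.

A boundary component containing $z$-arcs reads $\cdots f^{k_i}h_if^{k_{i+1}}h_{i+1}\cdots$, with $h_i\in H\setminus\{1\}$. By \eqref{axes}, the successive axes $A_i$ along it satisfy the hypotheses of Lemma~\ref{path}. Moreover, the number $d_{A_i}(A_{i-1},A_{i+1})$ determines the pair $(q,j)$ with $|k_i|=k(q,j)$. Since the $A_i$ are distinct, $S$ is not a disc.

Let $b$ be the number of boundary components, and choose one vertex on each. If the component contains $z$-arcs, take the midpoint of an $f$-arc, and assign to each lift the axis of the corresponding lifted arc. Otherwise take a subdivision point, and assign to each lift the axis $\gamma A$, where $\gamma$ is its element. Triangulate $S$ with these vertices, allowing identifications among the sides and vertices of a triangle. There are $T=b-2\chi(S)$ triangles.

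On each lifted edge whose ends have axes $X$ and $Z$, mark one point for each element of $[X,Z]$, in order. We do this equivariantly. By Lemma~\ref{path} and \eqref{axes}, we may take the marked points on $\partial S$ to be exactly the midpoints of the $f$-arcs, other than the vertices. In each triangle, join the two marked points of each shared element by an arc cutting off the corresponding corner. By Lemma~\ref{tripod} these arcs can be drawn disjointly. They form an embedded 1-manifold in $S$, whose components we call \textit{tracks}. Along a lifted track, both the axis $Y\in[X,Z]$ and the number $d_Y(X,Z)$ are constant.

A \textit{gap} is a segment of an edge between two consecutive marked points. If both ends of a gap are shared at the same corner of an adjacent triangle, a rectangle in that triangle joins it to a gap on another side. By Lemma~\ref{tripod}, this fails for at most three gaps on each side of each triangle. Starting from a gap on $\partial S$ and following the rectangles, we obtain a strip. It ends at a different gap on $\partial S$ or at one of at most $9T$ failures, and distinct strips cannot end at the same failure.

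At least $99U-2b$ gaps lie inside $z$-arcs. Suppose that a strip starting at one of them ends on $\partial S$. It starts between $f$-arcs with indices $(q,j)$ and $(q,j+1)$. Since the numbers $d_Y$ are constant along tracks, it ends between successive $f$-arcs with the same indices. These lie in a single $z$-arc, because $j$ and $j+1$ are not both in $\{1,100\}$. As $S$ is oriented, $\partial S$ meets the two sides of the strip in opposite orders at its two ends. Hence one of the two $z$-arcs is labelled $z_q$ and the other $z_q^{-1}$.

Lift the strip, and let $Y\neq Y'$ be the axes of its two sides. Let $\gamma$ be the element at the terminal point of the lifted arc $z_q$, and $\gamma'$ the element at the initial point of the lifted arc $z_q^{-1}$. From either point we read the same word to reach the $f$-arc with index $(q,j)$, and likewise for $(q,j+1)$. Hence $\gamma^{-1}Y=\gamma'^{-1}Y$ and $\gamma^{-1}Y'=\gamma'^{-1}Y'$. By \eqref{free}, $\gamma=\gamma'$. Extending one side of the strip along the two $z$-arcs to these points, and pushing it off $\partial S$, we obtain a bridge. This is a contradiction.

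Therefore $99U\leq9T+2b=11b-18\chi(S)$. For an annulus the right side is 22, which is impossible. So $\chi(S)<0$, and $b\leq2-\chi(S)\leq-3\chi(S)$ gives the result.
\end{proof}

\subsection{The element associated with a Turing machine}
Let $\epsilon_1,\epsilon_2,\ldots\in\{0,1,\dots,6\}$ be a sequence such that $\epsilon_k$ can be computed in time polynomial in $k$. Put $\epsilon_0=0$ and
\[
\omega_k=\sum_{j>k}\epsilon_j2^{k-j}\in[0,6],\qquad\omega=\omega_0.
\]
Then $2\omega_k=\epsilon_{k+1}+\omega_{k+1}$.

As in \cite{Post}, we write a configuration of a deterministic one-tape Turing machine as a word, with a \textit{state letter} at the position of the head. The tape ends with a marker $\$$, next to which cells may be added or deleted. The machine then consists of a finite alphabet $\Delta$ and finitely many \textit{rules} $\ell\to\ell'$, each replacing a subword $\ell$ by $\ell'$. Both $\ell$ and $\ell'$ contain exactly one state letter, and at most one rule applies to any word with exactly one state letter.

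Let $\la,\lb,\lc$ be tape letters and $\st_0,\st_1$ state letters, and put
\[
I_{j,k}=\st_0\,\la^j\lc\,\la^k\,\$,\qquad O_k=\st_1\,\la^k\lb^{\epsilon_k}\,\$\qquad(j,k\geq0).
\]
Choose a machine with no rule for the state $\st_1$ which behaves as follows. Started at $I_{j,k}$ with $j\neq k$, it stops in a state other than $\st_1$. Started at $I_{k,k}$, it performs a computation
\[
I_{k,k}=B_{k,0}\to B_{k,1}\to\dots\to B_{k,t_k}=O_{k+1},
\]
where $t_k$ is bounded by a polynomial in $k$. The lengths of the $B_{k,i}$ are then polynomially bounded too.

We define $\nu:\Delta^*\to[0,12]$. Suppose that the rules lead from $B$, in zero or more steps, to a word $\st_1X\$$, where $X$ consists of $k$ letters $\la$ and $l$ letters $\lb$ in some order. Then put $\nu(B)=\omega_k+\min\{l,6\}$. For every other $B$ put $\nu(B)=12$. The rules are deterministic and preserve the number of state letters. Hence $\nu$ is well defined, and it is unchanged when a rule is applied. We have
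\begin{equation}\label{nu}
\nu(O_0)=\omega,\qquad\nu(I_{j,k})\geq\omega_j+\omega_k.
\end{equation}
Indeed, $\nu(I_{j,k})=12$ if $j\neq k$, and $\nu(I_{k,k})=\omega_{k+1}+\epsilon_{k+1}=2\omega_k$.

Take $H$, $\Phi$ and $D$ from Proposition~\ref{qm}, and fix an even integer $M\geq6D+12$. Put $s=(\la,1)$, so that $\Phi(s)=0$. We abbreviate $\#_+$ to $\#$. For $h\in H$, let $h^*$ be obtained from $h^{-1}$ by exchanging $\#_+$ and $\#_-$ in both coordinates. Then $(hh')^*=h'^*h^*$ and $\Phi(h^*)=\Phi(h)$.

Let $m$ be a positive integer, to be chosen in the proof of Proposition~\ref{upper}. Define a directed graph with vertices $v_0,v_1,v_2,v_3$ by the following table. Each edge $e$ has a label $h_e\in H$ and a \textit{cost} $\kappa(e)$.
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{l|l|c|c}
edges&label&number&cost\\\hline
loop at $v_0$&$((\#O_0)^{-1},1)$&$1$&$-\omega$\\
loops at $v_1$&$(\ell,\ell')$ for each rule $\ell\to\ell'$&$m$&$0$\\
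loops at $v_1$&$(x,x)$ for each $x\in\Delta\cup\{\#_+\}$&$m$&$0$\\
loops at $v_1$&$(\#_-,\#_-)$&$m+1$&$0$\\
loops at each of $v_2,v_3$&$(\la,\la)$&$m$&$0$\\
loops at each of $v_2,v_3$&$(\lb,1)$&$m$&$1$\\
loops at each of $v_2,v_3$&$(\lb^{-M},1)$&$m$&$0$\\
$v_2\to v_3$&$(\$\#\st_1,\ \lc)$&$1$&$0$\\
$v_3\to v_2$&$(\$\#\st_1,\ \$\#\st_0)$&$1$&$0$
\end{tabular}
\end{center}
The \textit{mirror image} of this graph has vertices $v_i^*$. It is obtained by reversing each edge, replacing each label $h$ by $h^*$, and keeping the costs. Let $\Gamma$ be the disjoint union of the graph, its mirror image, and a ninth vertex with one loop. This last loop has cost $0$ and label $s^{-|\Gamma|}$, where $|\Gamma|$ is the number of all edges of $\Gamma$.

At each vertex of $\Gamma$, as many edges enter as leave. The total cost is $4m-2\omega$. Identify the vertex set with $Q$, and write $e_-$ and $e_+$ for the initial and terminal vertices of $e$. Taking the edges in any order, define
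\begin{equation}\label{w}
w=\prod_{e}\left(z_{e_-}^{-1}\,h_e\,z_{e_+}\,s\right)\in G.
\end{equation}
By \eqref{pA}, $p(w)$ is pseudo-Anosov.

A \textit{walk} is a nonempty directed edge path $W$ in $\Gamma$. Let $h(W)$ be the product of its labels and $\kappa(W)$ the sum of its costs.

\begin{lemma}\label{walks}
{\rm (a)} If $W$ is closed, then $\Phi(h(W))\leq\kappa(W)$.

{\rm (b)} For every walk $W$, we have $\Phi(h(W))\leq\kappa(W)+D+12$.

{\rm (c)} If $h(W)=1$, then $W$ is closed and $\kappa(W)\geq M$.
\end{lemma}
\begin{proof}
The statements are clear at the ninth vertex, and they are invariant under taking mirror images. So we only consider walks on $v_0,\dots,v_3$.

(a) At $v_0$, equality holds by \eqref{nu}. At $v_1$, the two coordinates of $h(W)$ are positive words with the same cyclic sequence of separators. Corresponding words between separators differ by applications of rules. Hence $\Phi(h(W))=0=\kappa(W)$. If $W$ stays at $v_2$ or stays at $v_3$, then no separator occurs, and $\Phi(h(W))=0\leq\kappa(W)$.

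Otherwise $W$ alternates between $v_2$ and $v_3$, and $h(W)$ is conjugate in $H$ to
\[
\Big(\prod_i\#\,\st_1X_i\$\ \#\,\st_1X_i'\$\ ,\ \ \prod_i\#\,I_{j_i,k_i}\Big).
\]
Here $X_i$ and $X_i'$ are the reduced words in $\la,\lb,\lb^{-1}$ read during the $i$th stays at $v_2$ and $v_3$, and they contain $j_i$ and $k_i$ letters $\la$. If $X_i$ is positive, then its number of letters $\lb$ is at most the cost of that stay. So $\nu(\st_1X_i\$)$ is at most $\omega_{j_i}$ plus this cost. If $X_i$ is not positive, it contributes nothing to $\varphi_\nu$, and the same bound holds for its contribution. The same applies to $X_i'$. Now (a) follows from \eqref{nu}.

(b) If $W$ is not closed, then $We$ is closed for one of the two edges $e$ between $v_2$ and $v_3$. This edge has $\kappa(e)=0$ and $|\Phi(h_e)|\leq12$. Apply (a) to $We$.

(c) A walk at $v_0$ has nontrivial label. All other edges, except the loops $(\lb,1)$ and $(\lb^{-M},1)$, have a nonempty positive word as second coordinate. So $W$ consists of these two kinds of loops, and the number of loops $(\lb,1)$ is a positive multiple of $M$.
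\end{proof}

\subsection{The upper bound}
Let $\tilde G$ be the free product of $H$ and the free group on the symbols $z_q$. Formula \eqref{w} defines an element of $\tilde G$, again denoted by $w$, which maps to $w\in G$.

\begin{lemma}\label{glue}
Let $W_j$ be countably many closed walks with weights $\lambda_j\geq0$. Suppose that they traverse each edge of $\Gamma$ with total weight $1$, counted with multiplicity. Then every homogeneous quasimorphism $\eta$ on $\tilde G$ satisfies
\[
\Big|\eta(w)-|\Gamma|\,\eta(s)-\sum_j\lambda_j\,\eta(h(W_j))\Big|\leq\Big(|\Gamma|-\sum_{h(W_j)=1}\lambda_j\Big)D(\eta).
\]
\end{lemma}
\begin{proof}
First suppose that there are finitely many walks, and that all $r\lambda_j$ are integers for some integer $r\geq1$. Take $r$ annuli, each with boundary labels $w$ and $w^{-1}$, and take $r\lambda_j$ copies of each $W_j$. For each edge $e$, match its $r$ occurrences in these walks with the $r$ occurrences of $h_e$ on the circles labelled $w$. Whenever $e'$ follows $e$ cyclically in a walk, attach a band joining the arc $z_{e_+}$ after $h_e$ to the arc $z_{e'_-}^{-1}$ before $h_{e'}$. These two labels are inverse to each other, so the map to $K(\tilde G,1)$ and the orientation extend over the band.

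The resulting surface has Euler characteristic $-r|\Gamma|$. Its boundary consists of $r$ copies of $w^{-1}$, of $r\lambda_j$ copies of each $h(W_j)$, and of positive powers of $s$ with total exponent $r|\Gamma|$. Cap off the circles with $h(W_j)=1$ by discs. Each component still has a boundary circle $w^{-1}$ and a boundary circle which is a power of $s$, so it is not a disc. Lemma~\ref{surf}(b) gives the inequality.

In general, keep a large finite number of the walks and lower their weights slightly to rational numbers. The missing weights form a small nonnegative rational circulation on $\Gamma$. It is a sum of simple directed cycles with small rational weights, and we add these cycles to the family. Since $|\eta(h(W))|$ is at most a constant times the length of $W$, and the weighted sum of the lengths of the $W_j$ is $|\Gamma|$, the inequality passes to the limit.
\end{proof}

\begin{prop}\label{upper}
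If $m$ is large enough, then $w\in[G,G]$ and
\[
2\scl_G(w)\leq|\Gamma|-\frac{4m-2\omega}{M}.
\]
A suitable $m$ can be computed from the machine and a polynomial bound on $t_k$.
\end{prop}
\begin{proof}
We construct a family as in Lemma~\ref{glue}. Loops with the same vertex and label are interchangeable, and we spread weight evenly over them. Start with the following closed walks and their mirror images.
\begin{description}
\item[{\rm (i)}] The loop at $v_0$, with weight $1$.
\item[{\rm (ii)}] For each $k\geq0$, the walk going once around $v_2\to v_3\to v_2$ and reading $(\la,\la)^k(\lb,1)^{\epsilon_k}$ at each of the two vertices, with weight $2^{-k-1}$. Its label is conjugate to $((\#O_k)^2,\#B_{k,0})$.
\item[{\rm (iii)}] For $k\geq0$ and $0\leq i<t_k$, the walk at $v_1$ which applies one rule and copies all other letters, with label $(\#B_{k,i},\#B_{k,i+1})$ and weight $2^{-k-1}$.
\item[{\rm (iv)}] For $k\geq0$ and $0\leq i\leq t_k$, the walk at $v_1^*$ made of loops $(x,x)^{-1}$, with label $(\#B_{k,i},\#B_{k,i})^{-1}$ and weight $2^{-k-1}$.
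\end{description}
By the polynomial bounds, the weighted sum of the lengths of all these walks is finite. It does not depend on $m$. Let $m$ be any larger integer.

Let $\eta$ be a homogeneous quasimorphism on $\tilde G$. On $H$ it has the form $\eta(u,v)=\eta_1(u)+\eta_2(v)$. For fixed $k$, the walks (ii)--(iv) therefore contribute
\[
2^{-k}\eta_1(\#O_k)-2^{-k-1}\eta_1(\#O_{k+1})
\]
to $\sum\lambda_j\eta(h(W_j))$. As $\eta_1(\#O_k)=O(k)$, the sum over $k$ is $\eta_1(\#O_0)$, which cancels the contribution of (i). The mirror images also contribute zero, because $h\mapsto\eta(h^*)$ is a homogeneous quasimorphism on $H$.

So far, the loop at $v_0$ and the two edges between $v_2$ and $v_3$ have been used with weight exactly $1$. At each of $v_2$ and $v_3$, the loops $(\lb,1)$ have been used with total weight $\sum_k2^{-k-1}\epsilon_k=\omega/2$. At $v_1$, the loops $(\#_+,\#_+)$ have been used with total weight $t=\sum_k2^{-k-1}t_k$ by (iii). The loops $(\#_-,\#_-)$ have been used with total weight $t+1$ by the mirror images of (iv). We complete the family as follows.
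\begin{description}
\item[{\rm (v)}] At each of $v_2$ and $v_3$, add the walk $(\lb,1)^M(\lb^{-M},1)$ with weight $(m-\omega/2)/M$, and add the mirror images. This uses up the loops $(\lb,1)$ and their mirror images.
\item[{\rm (vi)}] Add every loop which is not yet used up, as a walk of length one, with its remaining weight.
\end{description}
The walks (v) have trivial labels and total weight $(4m-2\omega)/M$. In (vi), a label $h$ at $v_i$ has the same total weight as the label $h^*$ at $v_i^*$. We have $h^*=h^{-1}$, except for the labels $(\#_+,\#_+)$ and $(\#_-,\#_-)$, and these two have the same remaining weight $m-t$. Hence the contributions of (vi) cancel, except for that of the loop at the ninth vertex, which is $-|\Gamma|\eta(s)$. Lemma~\ref{glue} now gives
\[
|\eta(w)|\leq\Big(|\Gamma|-\frac{4m-2\omega}{M}\Big)D(\eta).
\]
In particular, every homomorphism $\tilde G\to\mathbb R$ vanishes on $w$. The abelianization of $\tilde G$ is free abelian, so $w\in[\tilde G,\tilde G]$. The proposition follows from Theorem~\ref{bavard} and the homomorphism $\tilde G\to G$.
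\end{proof}

\subsection{The lower bound}
\begin{prop}\label{lower}
With $m$ as in Proposition~\ref{upper}, we have
\[
2\scl_G(w)\geq2\scl_{\bar G}(w)\geq|\Gamma|-\frac{4m-2\omega}{M}.
\]
\end{prop}
\begin{proof}
Let $S$ be a surface as in Lemma~\ref{surf}(a) for $w\in\bar G$, with total exponent $r$. After a homotopy, \eqref{w} makes $S$ a labelled surface with $2r|\Gamma|$ $z$-arcs.

Suppose that $S$ has a bridge, and cut along it. In the new boundary, one copy of the bridge lies between the arcs $z_q$ and $z_q^{-1}$, and the three together form a null-homotopic loop. The other copy is null-homotopic by itself. Absorb both loops into neighboring arcs. We obtain a labelled surface with two fewer $z$-arcs, and with Euler characteristic larger by one. On its boundary, an arc $h_e$ with $e_+=q$ is now followed by an arc $h_{e'}$ with $e'_-=q$, and two arcs $s$ have become adjacent.

Repeat this until we reach a labelled surface $S'$ with no bridge. Let $U$ be its number of $z$-arcs. For each $q$, the labels $z_q$ and $z_q^{-1}$ occur equally often on $\partial S'$, since they do so in $w$. Each maximal run of $H$-arcs either consists of arcs $s$ or spells a walk in $\Gamma$. The walk is closed if the run is a whole boundary circle. Together these walks traverse every edge $r$ times.

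A run between two $z$-arcs has nontrivial product. This is clear for a run of arcs $s$. If the run spells a walk $W$ with $h(W)=1$, then $W$ is closed by Lemma~\ref{walks}(c). The boundary then contains a path $z_q^{-1}h(W)z_q$, and pushing it into the interior gives a bridge, which is impossible. Thus Lemma~\ref{rigid} applies to every component of $S'$ which has a $z$-arc.

Let $c$ be the number of disc components of $S'$. Let $S''$ be the union of the other components, and put $X=-\chi(S'')\geq0$. We made $r|\Gamma|-U/2$ cuts, so
\begin{equation}\label{euler}
-\chi(S)=r|\Gamma|-\frac U2-c+X.
\end{equation}
By Lemma~\ref{rigid}, all $z$-arcs lie on $S''$ and $99U\leq51X$. Since $s$ has infinite order and $H$ embeds in $\bar G$, the boundary of each disc spells a closed walk with trivial label. By Lemma~\ref{walks}(c), the walks on $\partial S''$ therefore have total cost at most $r(4m-2\omega)-Mc$.

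Now sum $\Phi$ over the boundary circles of $S''$. By Lemma~\ref{surf}(b), the sum is at least $-DX$. To bound it from above, split each circle containing $z$-arcs into its $z$-arcs and runs. This changes the sum by at most $2DU$. The values on the $z$-arcs cancel, and powers of $s$ contribute zero. Apply Lemma~\ref{walks}(a) to the walks which form whole circles, and Lemma~\ref{walks}(b) to the $U/2$ other walks. We obtain
\[
-DX\leq r(4m-2\omega)-Mc+2DU+(D+12)\frac U2.
\]
Since $M\geq6D+12$, it follows that
\[
c\leq\frac{r(4m-2\omega)}{M}+\frac X6+\frac U2.
\]
Substituting in \eqref{euler}, and using $U\leq\frac{51}{99}X\leq\frac56X$, we get
\[
-\chi^-(S)\geq-\chi(S)\geq r\Big(|\Gamma|-\frac{4m-2\omega}{M}\Big)+\frac56X-U\geq r\Big(|\Gamma|-\frac{4m-2\omega}{M}\Big).
\]
The proposition follows from Lemma~\ref{surf}(a).
\end{proof}

\subsection{Proofs of the theorems}
\begin{proof}[Proof of Theorem~\ref{thm3}]
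By Propositions~\ref{upper} and \ref{lower}, the element $x=w^M\in[G,G]$ satisfies
\begin{equation}\label{value}
\scl_G(x)=\Big(\frac M2|\Gamma|-2m\Big)+\sum_{k\geq1}\epsilon_k2^{-k}.
\end{equation}
The number in parentheses is a positive integer, and $p(x)$ is pseudo-Anosov.

Let $\xi$ be computable in polynomial time, with approximations $p_k2^{-k}$. Then $|p_k-2p_{k-1}|\leq3$, so we may take $\epsilon_k=p_k-2p_{k-1}+3$ for $k\geq1$. The series in \eqref{value} equals $\xi-p_0+3$. This proves the first assertion.

Next, let $T$ be an arbitrary Turing machine. Put $\epsilon_k=1$ if $k\geq1$ is a square and $T$ halts on empty input within $k$ steps, and put $\epsilon_k=0$ otherwise. From $T$ we can write down the rules of a machine for this sequence, together with a polynomial bound on $t_k$. Hence we can compute $m$ and $\Gamma$. The integers $N$, $M$ and $k(q,j)$, and the lifts of $f$, $L^N$ and $R^N$, do not depend on $T$. So we can compute from $T$ a word for $x=x_T$, and also the integer $n_T$ in parentheses in \eqref{value}.

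If $T$ does not halt, then $\scl_G(x_T)=n_T$. If $T$ halts, then the binary expansion in \eqref{value} is not eventually periodic, and $\scl_G(x_T)$ is irrational. Thus an algorithm for problem (1) would solve the halting problem. Finally, fix a machine $T_0$ which does not halt. Then $x_T^{\,n_{T_0}}$ and $x_{T_0}^{\,n_T}$ have the same stable commutator length if and only if $T$ does not halt. So problem (2) is also undecidable.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm1} and \ref{thm2}]
Take $G=\M_{g,n}$, and let $p$ be the identity. If $g\geq2$, let $Y_1$ and $Y_2$ be disjoint one-holed tori. If $g=1$ and $n\geq3$, take a one-holed torus and a disc with three punctures. If $g=0$ and $n\geq6$, take two discs with three punctures each. Let $G_i$ be the group of mapping classes supported in $Y_i$, and apply Theorem~\ref{thm3}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
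Let $c_1,\dots,c_{2g+1}$ be the standard chain of curves invariant under the hyperelliptic involution, and let $t_{c_i}$ be the Dehn twists about them. These twists generate $\mathcal H_g$. Since the chain fills the surface, $\mathcal H_g$ contains independent pseudo-Anosov elements. For (1), apply Theorem~\ref{thm3} to the inclusion $\mathcal H_g\to\M_g$, with $G_1=\langle t_{c_1},t_{c_2}\rangle$ and $G_2=\langle t_{c_4},t_{c_5}\rangle$.

For (2), use the homomorphism $B_n\to\M_{0,n+1}$, whose image has finite index. Let $Y_1$ be a disc containing three punctures, and let $Y_2$ be an annulus surrounding it and containing two more. Let $G_i$ consist of the braids supported in $Y_i$.

For (3), map $(F_2\times F_2)*\Z$ onto $\M_2$. Send the bases of the two factors $F_2$ to $t_{c_1},t_{c_2}$ and $t_{c_4},t_{c_5}$, and send the generator of $\Z$ to $t_{c_3}$. Take the two factors $F_2$ as $G_1$ and $G_2$.
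\end{proof}

\end{document}
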